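\documentclass[preprint]{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\vE}{v_{\mathrm E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{frontmatter}
\title{The critical Reynolds number of the wind-driven Ekman spiral and the onset of chaos}
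\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine where and how the Ekman spiral loses its stability in the 3D primitive equations driven by a constant wind stress over a deep ocean. Let $R$ be the Reynolds number of the Ekman transport and $H$ the depth in units of the Ekman layer. For $R\le 2$ every solution converges to the spiral. Instability sets in at $R_c=2+2(8+\sqrt2)^{1/2}H^{-1/2}+O(H^{-1})$. For every $R$ slightly above $R_c$, every sufficiently wide ocean has a compact invariant set of positive topological entropy. The same onset of chaos occurs in the 3D rotating Navier--Stokes equations if the vertical viscosity is small compared with the horizontal one. The proofs use no numerical input.
\end{abstract}
\end{frontmatter}

\section{Introduction}

A constant wind over a flat rotating ocean is the simplest model of a wind-driven current. We describe it by the 3D \emph{primitive equations}
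\begin{equation}\tag{PE}\label{eq:pe}
\left\{\begin{aligned}
\partial_t v-\nu_{\rH}\Delta_{\rH}v-\nu_z\partial_z^2v+u\cdot\nabla v+\rho_0^{-1}\nabla_{\rH}\pi+fv^\perp&=0,\\
\partial_z\pi+\rho_0g&=0,\\
\operatorname{div}u&=0
\end{aligned}\right.
\end{equation}
on a layer $\T^2\times(-h,0)$ over a square torus. Here $u=(v,w)$ is the velocity, $\pi$ the pressure, $\nu_{\rH},\nu_z>0$ are the viscosities, $f\neq0$ is the Coriolis parameter and $v^\perp=(-v_2,v_1)$. The boundary conditions are
\begin{equation}\label{eq:bc}
\partial_zv=\tau,\ w=0\ \text{ at }z=0,\qquad v=0,\ w=0\ \text{ at }z=-h .
\end{equation}
Thus the deep water is at rest, and the only forcing is the constant \emph{wind stress} $\tau\in\R^2$. The \emph{Ekman spiral} \cite{Ekm} is the equilibrium $\vE=\vE(z)$ given by $\nu_z\vE''=f\vE^\perp$ and \eqref{eq:bc}. We ask at which wind strength it ceases to be stable, and which motions appear at that point.

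\medskip
For the Navier--Stokes equations, stability of Ekman layers at small Reynolds numbers is well understood, see \cite{GM,HHMS,GS}. Their instability was found numerically by Lilly \cite{Lil} and by Faller and Kaylor \cite{FK}. The nonlinear instability theorems \cite{DG,FS} take an unstable eigenvalue as a hypothesis. For the wind-driven layer, the threshold and the first bifurcation were studied with numerical input in \cite{INT,Spo}. Formal and numerical studies of related instabilities, with a Stokes drift or a deformable surface, are \cite{SG,Pre}.

The primitive equations are globally well-posed for large data by the theorem of Cao and Titi \cite{CT}, see also \cite{HK}. Binz \cite{Bin} classified their behaviour near the Ekman spiral by two numbers attached to the linearization $A$, namely its spectral bound $s(A)$ and the right end $\alpha$ of its numerical range. The spiral attracts all solutions if $\alpha<0$, it is stable if $s(A)<0$, and it is unstable if $s(A)>0$. He calls the resulting regimes laminar, transitional and turbulent. This classification leaves open where the regimes lie in terms of the physical parameters, whether the third one occurs, and whether it contains any irregular motion.

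The last question is an instance of the proposal of Ruelle and Takens \cite{RT} that steady forcing produces chaotic fluid motion. Cadiot \cite{Cad} recently gave a computer-assisted proof of chaos for the Navier--Stokes equations on the torus with Kolmogorov's body force, near one value of the viscosity. Analytic proofs exist for model equations, for instance Ginzburg--Landau equations with additional terms \cite{TZ,OTZ}. We know of no earlier proof of chaos for the primitive equations, or for a Navier--Stokes flow driven only by constant boundary data.

\medskip
In the present article we answer the three questions for a deep ocean. Set
\[
R:=\frac{|\tau|}{|f|}\sqrt{\frac{\nu_z}{\nu_{\rH}}},\qquad H:=\frac hd,\qquad d:=\sqrt{\frac{2\nu_z}{|f|}} .
\]
The Reynolds number $R$ is the Ekman transport $\nu_z|\tau|/|f|$ divided by $\sqrt{\nu_{\rH}\nu_z}$. For large $H$ we obtain the following picture.
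\begin{itemize}
\item If $R\le2$, the Ekman spiral attracts every solution.
\item On wide tori it becomes unstable at a number $R_c(H)=2+O(H^{-1/2})$.
\item Immediately above $R_c(H)$, the dynamics on wide tori is chaotic.
\end{itemize}
So the transitional regime closes as $H\to\infty$, and the single number $R=2$ separates global relaxation from chaos.

\smallskip
The proof has four parts. First, we bound the energy production by a Hilbert--Schmidt norm which can be computed exactly and is sharp for long waves. Second, we show that this bound is asymptotically attained by an eigenfunction, an inertial oscillation trapped below the surface. Third, we compute the cubic coefficient of this wave. Its leading part cancels identically, because inertial oscillations without pressure do not interact. What remains is caused by the rigid lid and is purely imaginary to leading order. Fourth, we select four resonant waves near the critical one. Their amplitudes exchange energy in bursts, and between two bursts a relative phase either makes a full turn or does not. We show that every sequence of these two alternatives occurs.

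Several ideas are taken from elsewhere. Bursting in damped and driven wave interactions was studied formally and numerically in \cite{RO,HP}, and resonant quartets produce chaotic energy exchange in Hamiltonian equations \cite{GGMP}. Our matching of orbit segments is a topological form of Lin's method \cite{Lin}. The separation of critical and damped modes follows the Ginzburg--Landau approximation theory \cite{Sch}.

\medskip
Section~\ref{sec:main} contains the main results. Sections~\ref{sec:energy}, \ref{sec:onset} and \ref{sec:landau} treat the energy inequality, the onset of instability and the cubic coefficient. Section~\ref{sec:quartet} concerns the four-wave system, and Section~\ref{sec:chaos} transfers its dynamics to the fluid. Two explicit calculations are collected in the appendix.

\section{Main result}\label{sec:main}

After a reflection we may assume $f>0$. We measure time in units of $2/f$, depth in units of $d$, and horizontal length in units of $(2\nu_{\rH}/f)^{1/2}$. After rotating the axes we have
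\[
\nu_{\rH}=\nu_z=1,\qquad f=2,\qquad \tau=(-2R,0),\qquad \Omega=\T^2_L\times(-H,0).
\]
Here $L$ is the side of the torus. Its dual lattice $\Gamma_L$ is a rotated copy of $\frac{2\pi}L\mathbb Z^2$. Let $\mathbb P$ be the orthogonal projection of $\rL^2(\Omega)^2$ onto the fields with divergence-free vertical average. The difference $y=v-\vE$ solves
\begin{equation}\label{eq:y}
\partial_ty=Ay-B(y,y),\qquad \partial_zy|_{z=0}=0,\quad y|_{z=-H}=0,
\end{equation}
where $w(y)=\int_z^0\operatorname{div}_{\rH}y$ and
\[
Ay=\mathbb P\bigl(\Delta y-\vE\cdot\nabla_{\rH}y-w(y)\vE'-2y^\perp\bigr),\qquad
B(y,\hat y)=\mathbb P\bigl(y\cdot\nabla_{\rH}\hat y+w(y)\partial_z\hat y\bigr).
\]
We put $s(A)=\sup\Re\sigma(A)$ and $\alpha=\sup\{\Re\langle Ay,y\rangle: y\in D(A),\ \|y\|_{\rL^2}=1\}$.

We use the following facts from \cite[Theorem 2.1 and Section 4]{Bin}. The operator $A$ generates an analytic semigroup and has compact resolvent, and \eqref{eq:y} is locally well-posed for data in $\rH^1$ with $\mathbb Py=y$ and $y|_{z=-H}=0$. If $\alpha<0$, all solutions are global and decay exponentially in $\rH^1$. If $s(A)<0$, this holds for small data. If $s(A)>0$, the zero solution is unstable in $\rH^1$.

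\begin{thm}[From global stability to chaos]\label{thm:main}
There is $H_0$ such that for every $H\ge H_0$ there is a number
\[
R_c=R_c(H)=2+2\sqrt{8+\sqrt2}\;H^{-1/2}+O(H^{-1})
\]
with the following properties.
\begin{enumerate}[(a)]
\item If $R\le2$, then $\alpha<0$ for every $L$. Hence every solution converges exponentially to the Ekman spiral.
\item If $R<R_c$, then $s(A)<0$ for every $L$. If $R>R_c$, then $s(A)>0$ for all sufficiently large $L$.
\item There are $R_1>R_c$ and $c,C>0$, depending only on $H$, such that for
\[
R_c<R<R_1\qquad\text{and}\qquad L\ge \frac{C}{R-R_c}
\]
the semiflow of \eqref{eq:pe}, \eqref{eq:bc} has a compact invariant set $\mathcal K\subset\rH^1(\Omega)$ of global strong solutions with
\[
h_{\rm top}(\mathcal K)\ge c\,(R-R_c),\qquad \sup_{v\in\mathcal K}\|v-\vE\|_{\rL^\infty}\le C\sqrt{R-R_c}.
\]
\end{enumerate}
\end{thm}

Here $h_{\rm top}$ is the topological entropy of the time-one map. The direction of the wind relative to the torus is arbitrary. The theorem has the following immediate consequence.

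\begin{cor}[Sharp threshold]
For every $\eps>0$ and all sufficiently large $H$, the flow is globally stable for $R\le2$, while for an open interval of Reynolds numbers in $(2,2+\eps)$ it has positive topological entropy on all sufficiently wide tori.
\end{cor}

The hydrostatic approximation is not responsible for the chaos. The Ekman spiral is also an equilibrium of the rotating Navier--Stokes equations
\begin{equation}\tag{NS}\label{eq:ns}
\partial_tu-\nu_{\rH}\Delta_{\rH}u-\nu_z\partial_z^2u+u\cdot\nabla u+\rho_0^{-1}\nabla\pi+fe_3\times u=-ge_3,\qquad\operatorname{div}u=0,
\end{equation}
with the boundary conditions \eqref{eq:bc}.

\begin{thm}[Navier--Stokes equations]\label{thm:ns}
Fix $H\ge H_0$. If $\nu_z/\nu_{\rH}>0$ is sufficiently small, there is a number $R_c^{\rm NS}$ such that the Ekman spiral is linearly stable for \eqref{eq:ns} when $R<R_c^{\rm NS}$, and Theorem~\ref{thm:main}(c) holds for \eqref{eq:ns} with $R_c^{\rm NS}$ in place of $R_c$. The constants may depend on $\nu_z/\nu_{\rH}$, and $R_c^{\rm NS}\to R_c$ as $\nu_z/\nu_{\rH}\to0$.
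\end{thm}

\begin{rem}[Scope]
We do not claim that $\mathcal K$ is attracting. We also leave open whether chaos persists for all $R>R_c$, and whether the spiral attracts all solutions in the window $2<R<R_c$.
\end{rem}

\section{Ekman spiral and energy inequality}\label{sec:energy}

Identify $\R^2$ with $\mathbb C$ and put $\gamma=1+i$. Then
\[
\vE(z)=-2R\,\frac{\sinh\gamma(z+H)}{\gamma\cosh\gamma H}.
\]
This function and its first two derivatives are $O(Re^z)$. They differ by $O(Re^{-H})$ from those of the half-space spiral $-2R\gamma^{-1}e^{\gamma z}$.

On the Fourier mode $e^{ik\cdot x}y(z)$ the operator $A$ acts as an operator $A_k$ on the space $\{y\in\rL^2(-H,0)^2: k\cdot\int y=0\}$. For $k\ne0$ write $k=\kappa(\cos\vartheta,\sin\vartheta)$ with $\kappa>0$. Let $y_1,y_2$ be the components of $y$ along $k$ and $k^\perp$, and set
\[
a=y_1+iy_2,\qquad b=y_1-iy_2,\qquad \psi=\int_z^0y_1=\frac12\int_z^0(a+b).
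\]
Then $w=i\kappa\psi$, and $\psi$ vanishes at both ends. Writing $e^{-i\vartheta}\vE=v_\parallel+iv_\perp$ with real $v_\parallel,v_\perp$, we have
\[
\Re\langle A_ky,y\rangle=\cP-\cD,\qquad \cD=\int|y'|^2+\kappa^2|y|^2,\qquad
\cP=\kappa\Im\int\psi\,(v_\parallel'\bar y_1+v_\perp'\bar y_2).
\]
Minimizing $\cD$ with $y(0)$ fixed and $y(-H)=0$ gives
\begin{equation}\label{eq:trace}
\kappa|y(0)|^2\le\tanh(\kappa H)\,\cD .
\end{equation}

\begin{lem}[Energy production]\label{lem:energy}
For $H\ge1$ we have
\begin{align}
|\cP|&\le\tfrac R2\bigl((1+\kappa/2)^{-1/2}+CH^2e^{-H}\bigr)\cD,\label{eq:P1}\\
\cP&=\tfrac R4\kappa\cos\vartheta\,\bigl(|a(0)|^2-|b(0)|^2\bigr)+O\bigl(R\sqrt\kappa+RH^2e^{-H}\bigr)\cD\quad\text{if }\kappa\le1.\label{eq:P2}
\end{align}
\end{lem}

\begin{proof}
Replacing $\vE$ by the half-space spiral changes $\cP$ by at most $CRe^{-H}\kappa H\|y\|_2^2\le CRH^2e^{-H}\cD$. We make this replacement and extend $y$ by zero. Equip $\rH^1(-\infty,0)$ with the norm $(\|\phi'\|_2^2+\kappa^2\|\phi\|_2^2)^{1/2}$, and define an operator $T$ on this space by
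\[
(T\phi,\hat\phi)=\kappa\int_{-\infty}^0e^{\gamma z}\Bigl(\int_z^0\phi\Bigr)\overline{\hat\phi(z)}\,dz .
\]
Write $e^{-i\vartheta}T=T_1+iT_2$ with real operators $T_1,T_2$. Then $\cP=-2R\,(Ky,y)$, where
\[
K=\frac1{2i}\begin{pmatrix}T_1-T_1^*&-T_2^*\\T_2&0\end{pmatrix}.
\]
The operator $K$ is self-adjoint and purely imaginary, so its eigenvalues come in pairs $\pm\mu$. Hence
\[
16\|K\|^2\le8\|K\|_{\rm HS}^2=4\bigl(\|T\|_{\rm HS}^2-\tr T_1^2\bigr)\le4\|T\|^2_{\rm HS}-2\tr(T\bar T)+2|\tr T^2| .
\]
By \eqref{eq:tr1} and \eqref{eq:tr2} in the appendix, the right-hand side is at most $(1+\kappa/2)^{-1}$. This proves \eqref{eq:P1}.

For \eqref{eq:P2} we use $|y(z)-y(0)|\le|z|^{1/2}\cD^{1/2}$ and \eqref{eq:trace} to replace $y$ by $y(0)$, at the cost $O(R\sqrt\kappa)\cD$. It remains to note that $\int(-z)e^{-i\vartheta}\vE'=iRe^{-i\vartheta}$ and $4\Im(y_1\bar y_2)=|a|^2-|b|^2$.
\end{proof}

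\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $R\le2$ and let $H$ be large. For $\kappa\ge H^{-2}$, \eqref{eq:P1} gives $\cP\le(1-H^{-2}/8)\cD$. For $0<\kappa\le H^{-2}$, \eqref{eq:P2} and \eqref{eq:trace} give $\cP\le\cD/2$. For $k=0$ there is no production. Since $\cD\ge H^{-2}\|y\|_2^2$, we obtain $\alpha<0$.
\end{proof}

Since $A_{-k}=\overline{A_k}$, it suffices to study the spectrum for $\cos\vartheta\ge0$.

\begin{lem}[Localization]\label{lem:loc}
Consider a sequence with $H\to\infty$, $R\to2$ and $\cos\vartheta\ge0$, and eigenvalues $\lambda$ of $A_k$ with $\Re\lambda\ge0$. Then $\kappa\to0$, $\kappa H\to\infty$, $\vartheta\to0$ and $\lambda\to-2i$.
\end{lem}

\begin{proof}
Normalize the eigenfunction by $\cD=\frac12(\cD[a]+\cD[b])=1$. Then $\cP\ge1$, so $\kappa\to0$ by \eqref{eq:P1}. By \eqref{eq:P2} and \eqref{eq:trace},
\[
1-o(1)\le\tfrac12\kappa\cos\vartheta\,|a(0)|^2\le\tfrac12\cos\vartheta\tanh(\kappa H)\,\cD[a].
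\]
Hence $\vartheta\to0$, $\kappa H\to\infty$, $\cD[b]\to0$ and $\kappa|a(0)|^2\to2$. Since $|a(0)|^2\le2\|a\|_2\|a'\|_2$, we get $\kappa\|a\|_2\to1$, while $\kappa\|b\|_2\to0$. Finally $\kappa\|y\|_\infty^2\le\cD$, so pairing the eigenvalue equation with $y$ yields
\[
\tfrac12\lambda\bigl(\|a\|_2^2+\|b\|_2^2\bigr)=-i\bigl(\|a\|_2^2-\|b\|_2^2\bigr)+O(1).\qedhere
\]
\end{proof}

\section{The onset of instability}\label{sec:onset}

Put
\[
\xi=R\kappa/2,\qquad s^2=\lambda+2i+\kappa^2,\qquad \sigma^2=s^2-4i .
\]
Let $V$ be the function $e^{-i\vartheta}\vE$ for $R=2$, and let $U=(V+\bar V)/2$. The equation $A_ky=\lambda y$ reads
\begin{equation}\label{eq:ev}
\begin{gathered}
(s^2-\partial_z^2)a+P=F_a,\qquad(\sigma^2-\partial_z^2)b+P=F_b,\qquad\textstyle\int(a+b)=0,\\
F=\xi M(a,b),\qquad M(a,b):=-i\,(Ua+V'\psi,\ Ub+\bar V'\psi),
\end{gathered}
\end{equation}
with a constant $P$ and the boundary conditions of \eqref{eq:y}. In particular,
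\begin{equation}\label{eq:scaling}
\text{the spectrum of }A_k+\kappa^2\text{ depends on $R$ and $k$ only through }Rk .
\end{equation}

Let $G_s$ be the inverse of $s^2-\partial_z^2$ with these boundary conditions. Its kernel and the function $g_s=G_s1$ are
\[
G_s(z,z')=\frac{\cosh (s\max(z,z'))\,\sinh (s(\min(z,z')+H))}{s\cosh sH},\quad g_s=\frac1{s^2}\Bigl(1-\frac{\cosh sz}{\cosh sH}\Bigr).
\]
The first line of \eqref{eq:ev} is solved by $(a,b)=\cR_sF$, where
\begin{equation}\label{eq:R}
a=G_sF_a-Pg_s,\qquad b=G_\sigma F_b-Pg_\sigma,\qquad P=\frac{\int(F_ag_s+F_bg_\sigma)}{\int(g_s+g_\sigma)} .
\end{equation}
We use the norm $\|F\|=\sup e^{-z/2}|F|$ and the functional $\ell F=\int F_a$. Note that $\|My\|\le C\sup|y|/(1+z^2)$, uniformly in $H$.

\begin{lem}[Dispersion relation]\label{lem:disp}
Let $\eta:=\xi+(\xi H)^{-1}$ and $|\vartheta|$ be small. Then $A_k$ has an algebraically simple eigenvalue with
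\begin{equation}\label{eq:disp}
\frac s\xi=\cos\vartheta-3i\sin\vartheta+c(\vartheta)\,\xi-\frac1{\xi H}+O(\eta^2).
\end{equation}
The function $c$ is analytic and $\Re c(0)=-c_0$, where $c_0=2+\sqrt2/4$. The expansion holds holomorphically for small complex $\vartheta$ and small $|\arg\xi|$. If $R\le4$, there is no other eigenvalue with $\Re\lambda\ge0$ in a fixed neighbourhood of $-2i$.
\end{lem}

\begin{proof}
If $\Re\lambda\ge0$, we choose $s$ with $\Re s\ge\kappa\ge\xi/2$ and $|s|\le2\Re s$. For small $|s|$ we have
\[
|G_s|\le \frac C{|s|},\qquad |g_s|\le \frac C{|s|^2},\qquad s^2\!\int(g_s+g_\sigma)=H\bigl(1+O(|sH|^{-1}+|s|^2)\bigr).
\]
Thus $\|\xi M\cR_s\|\le C\xi/|s|$, and an eigenvalue requires $|s|\le C_1\xi$. We may assume $C_1\ge2$ and work on the set $\{|s|\le C_1\xi,\ \Re s\ge\xi/2\}$.

There, by Taylor expansion and $e^{-\xi H/4}=O(\eta^2)$,
\begin{gather*}
G_s(z,z')=s^{-1}+\min(z,z')+O\bigl((1+z^2+z'^2)\eta^2/\xi\bigr),\\
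s^2g_s=1+O\bigl((1+z^2)\eta^2\bigr),\qquad HP=\ell F+O(\eta)\|F\| .
\end{gather*}
Let $\mathbf 1=(1,0)$. Let $\cR_0F$ be the pair consisting of $\int\min(z,z')F_a(z')\,dz'$ and the decaying solution of $(-4i-\partial_z^2)b=F_b$, $b'(0)=0$, on the half-line. Then
\[
\cR_sF=\frac1s\Bigl(1-\frac1{sH}\Bigr)(\ell F)\mathbf 1+\cR_0F+O\bigl((1+z^2)\eta^2/\xi\bigr)\|F\| .
\]
Let $M_\infty$ be the operator $M$ for the half-space spiral. It differs from $M$ by $O(e^{-H/4})$. We obtain
\begin{equation}\label{eq:rank1}
\xi M\cR_sF=\frac\xi s\Bigl(1-\frac1{sH}\Bigr)(\ell F)M_\infty\mathbf 1+\mathcal TF,\qquad\mathcal T=\xi M_\infty\cR_0+O(\eta^2).
\end{equation}
Hence $1-\xi M\cR_s$ fails to be invertible exactly if
\[
\frac s\xi=\Bigl(1-\frac1{sH}\Bigr)\ell(1-\mathcal T)^{-1}M_\infty\mathbf 1=\Bigl(1-\frac1{sH}\Bigr)\bigl(\beta+c(\vartheta)\xi+O(\eta^2)\bigr).
\]
Here $\beta=\ell M_\infty\mathbf 1$ and $c(\vartheta)=\ell M_\infty\cR_0M_\infty\mathbf 1$ are computed on the half-line. Since $\int V=2ie^{-i\vartheta}$, we have
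\[
\beta=-i\int(U+V/2)=\cos\vartheta-3i\sin\vartheta .
\]
The value of $c(0)$ is found in \eqref{eq:c0}.

By Rouch\'e's theorem the scalar equation has exactly one root. It is simple and satisfies \eqref{eq:disp}. The resolvent of $A_k$, expressed through $(1-\xi M\cR_s)^{-1}$, therefore has a simple pole with a residue of rank one. All estimates persist for complex $\xi$ and $\vartheta$ if $\bar V$ is continued holomorphically in $\vartheta$.
\end{proof}

\begin{prop}[Onset]\label{prop:onset}
Let $H$ be large and $\delta=H^{-1/2}$. There are $R_c=2+4\sqrt{c_0}\,\delta+O(\delta^2)$ and a wave vector $k_c$, with $|k_c|/\delta\to c_0^{-1/2}$ and angle tending to $0$ as $H\to\infty$, such that the following holds at $R=R_c$.
\begin{enumerate}[(O1)]
\item The only eigenvalues with $\Re\lambda\ge0$ of the operators $A_k$, $k\in\R^2$, are a simple imaginary eigenvalue at $k_c$ and its conjugate at $-k_c$.
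\item The continuation $\lambda(k,R)$ of this eigenvalue satisfies $\partial_R\Re\lambda>0$ at $(k_c,R_c)$. There the Hessian in $k$ of $\Re\lambda$ is negative definite, and that of $\Im\lambda$ is indefinite.
\end{enumerate}
\end{prop}

\begin{proof}
The eigenvalue of Lemma~\ref{lem:disp} has $\Re\lambda=\xi^2(\Phi-4/R^2)$, where
\[
\Phi(\xi,\vartheta):=\frac{\Re s^2}{\xi^2}=1-10\sin^2\vartheta-2c_0\xi-\frac2{\xi H}+O(\eta^2+|\vartheta|\eta).
\]
On a fixed region of small $\eta$ and $|\vartheta|$ we have $\Phi\le1-c(\eta+\vartheta^2)$. So the maximum over this region is attained where $\eta+\vartheta^2=O(\delta)$.

Put $\xi=\delta x$ and $\vartheta=\delta^{1/2}t$. By \eqref{eq:disp} and Cauchy's estimates,
\[
\frac{\Phi-1}\delta\to-10t^2-2c_0x-\frac2x,\qquad\frac{\Im s^2}{\delta^{5/2}}\to-6x^2t
\]
in $C^2_{\rm loc}$. Hence $\Phi$ has a unique maximum point. It is nondegenerate and tends to $(x,t)=(c_0^{-1/2},0)$, and $\max\Phi=1-4\sqrt{c_0}\,\delta+O(\delta^2)$. We define $R_c$ by $4/R_c^2=\max\Phi$, and $k_c$ by the maximum point.

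Now (O1) follows from Lemmas~\ref{lem:loc} and \ref{lem:disp}. The claims on $\Re\lambda$ follow from $\Re\lambda=\xi^2(\Phi-4/R^2)$. In the rescaled Cartesian coordinates $(X,Y)=(x,xt)$ the limit $-6x^2t$ equals $-6XY$, which is indefinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We have $4\sqrt{c_0}=2(8+\sqrt2)^{1/2}$. By \eqref{eq:scaling}, at fixed $Rk\ne0$ the real parts of all eigenvalues increase strictly with $R$. So (O1) excludes eigenvalues with $\Re\lambda\ge0$ for $R<R_c$. For $R>R_c$ there is an open set of unstable wave vectors, and it meets $\Gamma_L$ for large $L$.
\end{proof}

\section{The Landau coefficient}\label{sec:landau}

In this section $R=R_c$ and $k=k_c$. Let $\zeta$ be the critical eigenfunction and $\lambda$ its eigenvalue. Let $\zeta^*$ be the left eigenfunctional with $\zeta^*(\zeta)=1$. We regard $B$ as acting on Fourier modes, and write $\tilde B(y,\hat y)=B(y,\hat y)+B(\hat y,y)$.

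As a wave vector tends to $0$ along a unit vector $e$, the corresponding operator tends to the operator $A_{0,e}$ given by $\partial_z^2y-2y^\perp$, projected onto $\{e\cdot\int y=0\}$. We also allow $e=0$, for which $A_{0,e}=A_0$. The spectrum of $A_{0,e}$ lies in $\Re\lambda\le-H^{-2}$. We define
\begin{gather*}
y_{(2)}=-(2\lambda-A_{2k})^{-1}B(\zeta,\zeta),\qquad y_{(0)}=A_{0,e}^{-1}\tilde B(\zeta,\bar\zeta),\\
\fg(e)=-\zeta^*\bigl(\tilde B(y_{(2)},\bar\zeta)+\tilde B(\zeta,y_{(0)})\bigr).
\end{gather*}
A change of the normalization of $\zeta$ multiplies $\fg$ by a positive number.

\begin{prop}[Landau coefficient]\label{prop:landau}
Normalize $\zeta$ by $\ell F=s$. Then, uniformly in $e$,
\[
\fg(e)=\frac{3i}{16}\,\frac{|k_c|}H\,(1+o(1))\qquad\text{as }H\to\infty .
\]
\end{prop}

\begin{proof}
We have $\kappa\asymp\delta$, $s=\kappa(1+o(1))$ and $\lambda=-2i+O(\delta^2)$. All constants are independent of $H$. Profiles are written in the components $(a,b)$ attached to $k_c$. Thus $\zeta=(a,b)$ and $\bar\zeta=(\bar b,\bar a)$.

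\emph{Step 1: the eigenfunctions.} By \eqref{eq:rank1} we have $\|F\|\le C\delta$, and hence $P=O(\delta^3)$. Then \eqref{eq:R} gives
\begin{equation}\label{eq:ef}
\begin{aligned}
|a-e^{sz}|&\le C\delta,&|a'|&\le C\delta e^{\kappa z/2}+C\delta^2e^{-\kappa(z+H)/2},\\
|b|&\le C\delta e^{z/2}+C\delta^3,\quad&|b'|&\le C\delta e^{z/2}+C\delta^3e^{-(z+H)} .
\end{aligned}
\end{equation}
In particular $\delta\|a\|_1+\|a'\|_1\le C$ and $\|b\|_1\le C\delta$.

The functional $\zeta^*$ is a multiple of $(\hat a,\hat b)\mapsto\int(\hat aa^*+\hat bb^*)$. Here $(a^*,b^*)$ solves \eqref{eq:ev} with $M$ replaced by its transpose, in which both $V'\psi$ and $\bar V'\psi$ are replaced by $\frac12\int_{-H}^z(V'a^*+\bar V'b^*)$. The transpose has the same mapping property as $M$. So we may normalize $(a^*,b^*)$ in the same way, and it also satisfies \eqref{eq:ef}. Consequently
\begin{equation}\label{eq:norm}
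\int a^2,\quad\int\bar aa^*,\quad\int(aa^*+bb^*)\quad\text{are all equal to}\quad\frac{1+o(1)}{2\kappa}.
\end{equation}

Put $\Psi=\int_z^0a$, so that $|\Psi|\le C\min(|z|,\delta^{-1})$, and define
\[
n_2=a^2+\Psi a',\qquad n_0=\bar\Psi a'-|a|^2 .
\]
From $a''=s^2a+P-F_a$ and $|F_a|+|F_a'|\le C\delta e^{z/2}$ we get
\[
|a''|\le C(\delta^2|a|+\delta^3+\delta e^{z/2}),\qquad |a'''|\le C(\delta^2|a'|+\delta e^{z/2}).
\]
It follows that both $n=n_0$ and $n=n_2$ satisfy
\begin{equation}\label{eq:n}
\|n\|_\infty+\delta\|n\|_1+\|n'\|_1\le C,\quad\|n'\|_\infty+\|n''\|_1+|n(-H)|\le C\delta,\quad n'(0)=0 .
\end{equation}
Before projection, and up to errors $O(\delta^2)$ in $\rL^1$ coming from $b$,
\[
B(\zeta,\zeta)=\bigl(\tfrac{i\kappa}2n_2,\,0\bigr),\qquad\tilde B(\zeta,\bar\zeta)=\bigl(-\tfrac{i\kappa}2n_0,\,\tfrac{i\kappa}2\bar n_0\bigr).
\]

\emph{Step 2: the second-order fields.} Let $N_2=H^{-1}\int n_2=2H^{-1}\int a^2=O(\delta)$. We claim that, up to $O(\delta^2)$ in $\rL^1$,
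\begin{equation}\label{eq:app}
y_{(2)}=\Bigl(\frac\kappa4n_2-\frac{3\kappa}{16}N_2,\ -\frac\kappa{16}N_2\Bigr),\qquad y_{(0)}=\Bigl(\frac\kappa4n_0,\ \frac\kappa4\bar n_0\Bigr).
\end{equation}
If $|m|$ is bounded and $\Re m\ge1/2$, then $G_m$ is bounded on $\rL^1$ and
\begin{equation}\label{eq:G}
\|G_m\phi-\phi/m^2\|_1\le C\bigl(\|\phi''\|_1+|\phi'(0)|+|\phi(-H)|\bigr).
\end{equation}

The problem for $y_{(2)}$ has the form \eqref{eq:ev}, with $s^2$ and $\sigma^2$ replaced by $-2i+O(\delta^2)$ and $-6i+O(\delta^2)$, and with $F=2\xi My_{(2)}-B(\zeta,\zeta)$. The denominator in \eqref{eq:R} is now $\frac{2i}3H+O(1)$, so the solution operator \eqref{eq:R} is bounded on $\rL^1$. For $F=-B(\zeta,\zeta)$ we find from \eqref{eq:n} and \eqref{eq:G} that $P=\frac{3\kappa}{8i}N_2+O(\delta^4)$, and the solution is as in \eqref{eq:app}. The term $2\xi M$ has norm $O(\delta)$ both on $\rL^1$ and from $\rL^\infty$ to $\rL^1$. Since the profile in \eqref{eq:app} is $O(\delta)$ in $\rL^\infty$, this term contributes $O(\delta^2)$.

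For $y_{(0)}$ and $e=0$ the claim is \eqref{eq:G} with $m^2=\pm2i$. For $|e|=1$ we have to add a multiple of $A_0^{-1}e$ which restores the constraint. We have $\|A_0^{-1}e\|_1\le CH$ and
\[
-e\cdot\int A_0^{-1}e=\Re\int g_\gamma\to\tfrac14 .
\]
So it suffices to show that the unconstrained solution has integral $O(\delta^4)$. Now $\tilde B(\zeta,\bar\zeta)=\partial_z(w\bar\zeta+\bar w\zeta)$ exactly, with $w=i\kappa\psi$. Hence this integral is bounded by $C\int|g_\gamma'||w||\zeta|$. Here $|g'_\gamma|\le Ce^{-(z+H)}$. For $z\le-H/2$, \eqref{eq:ef} gives $|\zeta|\le C\delta^2(z+H)$ and $|w|\le C\delta^3(z+H)^2$. This proves the claim.

\emph{Step 3: the cubic terms.} Let $\mathcal N$ be the integral of $\tilde B(y_{(2)},\bar\zeta)+\tilde B(\zeta,y_{(0)})$ against $(a^*,b^*)$. The projection can be omitted here. In the terms containing $\partial_zy_{(2)}$ or $\partial_zy_{(0)}$ we integrate by parts, using that $w$ vanishes at both ends, $|w|\le C$ and $|w'|\le C\delta$. With \eqref{eq:ef} this shows
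\[
|\mathcal N|\le C\delta\bigl(\|y_{(2)}\|_1+\|y_{(0)}\|_1\bigr)
\]
for arbitrary profiles in place of $y_{(2)}$ and $y_{(0)}$. So we may insert \eqref{eq:app} with an error $O(\delta^3)$. After that, every term containing $b$ or $b^*$ is $O(\delta^3)$ by \eqref{eq:ef} and \eqref{eq:n}. What remains is
\[
\mathcal N=\frac{i\kappa^2}4\int\Bigl[\tfrac12\Psi n_0'+a\Re n_0+\bar an_2-\tfrac12\bar\Psi n_2'\Bigr]a^*-\frac{3i\kappa^2}{16}N_2\int\bar aa^*+O(\delta^3).
\]
Since $n_0'=\bar\Psi a''-2\bar aa'-\bar a'a$ and $n_2'=aa'+\Psi a''$, the bracket vanishes identically. The result follows from $\fg=-\mathcal N/\int(aa^*+bb^*)$ and \eqref{eq:norm}.
\end{proof}

\section{Chaos in a resonant quartet}\label{sec:quartet}

Consider the system
\begin{equation}\label{eq:quartet}
\dot\sA_1=\lambda_1\sA_1+i\Bigl(2\sum_{j=1}^4|\sA_j|^2-|\sA_1|^2\Bigr)\sA_1+2i\bar\sA_2\sA_3\sA_4,
\end{equation}
together with the three equations obtained by exchanging $1\leftrightarrow2$ and $(1,2)\leftrightarrow(3,4)$. We take
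\begin{equation}\label{eq:param}
(\Re\lambda_1,\dots,\Re\lambda_4)=(\eps/2,\eps,-\nu,-\nu),\qquad\Im(\lambda_3+\lambda_4-\lambda_1-\lambda_2)=-1 .
\end{equation}
Let $I_n=|\sA_n|^2$, $J=(I_3+I_4)/2$ and $\theta=\arg(\bar\sA_1\bar\sA_2\sA_3\sA_4)$. Then
\begin{equation}\label{eq:I34}
\tfrac d{dt}(I_3-I_4)=-2\nu(I_3-I_4).
\end{equation}
Abbreviate
\[
N=I_1+I_2-1,\qquad D=I_1-I_2,\qquad p=4\sqrt{I_1I_2},\qquad r=p\sin\theta .
\]
On $\{I_3=I_4\}$ the variables $Z=(I_1,I_2,J,\theta)$ satisfy
\begin{equation}\label{eq:Z}
\begin{gathered}
\dot I_1=\eps I_1-Jr,\qquad\dot I_2=2\eps I_2-Jr,\qquad\dot J=J(r-2\nu),\\
\dot\theta=N+p\cos\theta-2J-8J(N+1)p^{-1}\cos\theta .
\end{gathered}
\end{equation}
A direct calculation shows that $E:=J(N+p\cos\theta)$ obeys
\begin{equation}\label{eq:E}
\dot E=\bigl(\tfrac32\eps-2\nu\bigr)E+\tfrac\eps2J(3-D).
\end{equation}
We use the section $\Sigma=\{\theta\equiv\pi \bmod 2\pi,\ J>1\}$, with coordinates $(I_1,I_2,J)$.

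\begin{prop}[Robust symbolic dynamics]\label{prop:ode}
There are $\nu,\eps,\eps_0>0$, a compact box $\cQ\subset\R^3$ and continuous maps $Z_j^\pm:\cQ\to\Sigma$, $j=0,1$, with the following properties.
\begin{enumerate}[(i)]
\item The orbit of \eqref{eq:Z} starting at $Z^-_j(\sfp)$ stays in $\{I_1,I_2,J>0\}$ and first returns to $\Sigma$ at $Z_j^+(\sfp)$. At both ends $\dot\theta>0$ and $J>2$. In between, $\theta\equiv\pi$ occurs only where $J<1/2$. The total increase of $\theta$ is $2\pi j$.
\item Let $(j_n)\in\{0,1\}^{\N_0}$, and let $e_n:\cQ^{\N_0}\to\R^3$ be continuous in the product topology with $|e_n|\le\eps_0$. Then there is $\sfp=(\sfp_n)\in\cQ^{\N_0}$ with
\[
Z^+_{j_n}(\sfp_n)+e_n(\sfp)=Z^-_{j_{n+1}}(\sfp_{n+1})\qquad\text{for all }n\ge0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
We construct a cycle for $\eps=0$, consisting of a burst and a slow drift along $J=0$. Then we show that the drift can be passed in two ways.

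\emph{Step 1: bursts.} Let $\eps=0$. Then $D$ is constant and $\{E=0\}$ is invariant. On $\{E=0,\ J>0\}$ we have $p\cos\theta=-N$, and hence $(3N+4)^2-3r^2=4+12D^2$. Define $u$ by
\[
3N+4=\sqrt{4+12D^2}\,\cosh u,\qquad\sqrt3\,r=\sqrt{4+12D^2}\,\sinh u .
\]
Then $\dot u=-2\sqrt3J$. Therefore $J+I_1-\nu u/\sqrt3$ is conserved, and
\[
6I_1=\sqrt{4+12D^2}\,\cosh u-1+3D .
\]
For $(x,D)$ near $(6,3)$, let $u(x,D)>0$ be the solution of this equation with $I_1=x$. Let $x_0(D)$ be the value of $I_1$ at $u=0$, and let $r_0=\sqrt{p^2-N^2}$. At $(6,3)$ we have $\cosh u=\sqrt7$, $r_0=\sqrt{224}$ and $x_0=(8+\sqrt{112})/6<3.1$.

For small $\nu$ there is an orbit which leaves $\{J=0\}$ at $(I_1,D)=(x,D)$ and runs from $u=u(x,D)$ to $u=0$. There is also an orbit which runs from $u=0$ to $u=-u(x,D)$ and tends to $\{J=0\}$ at $(x,D)$. At $u=0$ they have $J=J_+(x,D)$ and $J=J_-(x,D)$, respectively, where
\[
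J_\pm(x,D)=x-x_0(D)\mp\nu u(x,D)/\sqrt3>2,\qquad\partial_xJ_\pm=1\mp2\nu/r_0 .
\]
Along both orbits $I_1,I_2,N>0$, so $\cos\theta<0$. Moreover $\theta\equiv\pi$ holds exactly at $u=0$, where $\dot\theta=2J(4(N+1)/p-1)>0$.

\emph{Step 2: the cycle.} On $\{J=0\}$, in the slow time $T=\eps t$, we have $dI_1/dT=I_1$ and $dI_2/dT=2I_2$. An orbit starting at $(I_1,D)=(x,3)$, with $x$ slightly below $6$, returns transversally to $D=3$ at $I_1=X$, where $1/x+1/X=1/3$. For small $\eta>0$ put
\[
x_*=\frac6{1+\eta},\qquad X_*=\frac6{1-\eta},\qquad\nu=\frac{\sqrt3\,(X_*-x_*)}{u(X_*,3)+u(x_*,3)}=\frac{6\sqrt3\,\eta}{u(6,3)}+O(\eta^2).
\]
Then $\varphi(x):=J_+(X(x),3)$ satisfies $\varphi(x_*)=J_-(x_*,3)$, and
\begin{equation}\label{eq:hyp}
\frac{|\varphi'(x_*)|}{\partial_xJ_-(x_*,3)}=1+4\eta-\frac{4\nu}{\sqrt{224}}+O(\eta^2)>1,
\end{equation}
because $u(6,3)>1$ and $6\sqrt3<\sqrt{224}$. We fix such an $\eta$, and hence $\nu$.

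Let $\cQ=[x_*-l,x_*+l]\times[3-l',3+l']^2$ with $0<l'\ll l\ll1$. For $\sfp=(x,D^-,D^+)\in\cQ$ let $\mathcal I(T)$, $0\le T\le T_1$, be the slow orbit which starts at $(I_1,D)=(x,D^-)$ and ends at a point $(X(\sfp),D^+)$ near $(X_*,3)$. Along it $r_0>2\nu$.

\emph{Step 3: the two passages.} Define $T_m\in(0,T_1)$ and $\Lambda>0$ by
\[
\int_0^{T_m}(r_0+2\nu)\,dT=\int_{T_m}^{T_1}(r_0-2\nu)\,dT=\Lambda .
\]
Consider the solution of \eqref{eq:Z} which at $t=0$ has $(I_1,I_2)=\mathcal I(T_m)$, $J=e^{-\Lambda/\eps}$, and $\theta=\pi$ if $j=0$, or $\theta=0$ if $j=1$. Let $Z_j^+(\sfp)$ and $Z_j^-(\sfp)$ be its next and its previous intersection with $\Sigma$. We claim that these exist for small $\eps$, and that in the coordinates $(J,D,E/\eps)$ on $\Sigma$
\begin{equation}\label{eq:lim}
\begin{aligned}
Z_j^+(\sfp)&\to\bigl(J_+(X(\sfp),D^+),\ D^+,\ K_+(\sfp)(3-D^+)\bigr),\\
Z_j^-(\sfp)&\to\bigl(J_-(x,D^-),\ D^-,\ -K_-(\sfp)(3-D^-)\bigr)
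\end{aligned}
\end{equation}
as $\eps\to0$, uniformly on $\cQ$. Here $K_\pm$ are positive continuous functions.

Fix a small $J_0>0$. While $J\le J_0$ we have $\dot\theta=N+p\cos\theta+O(J)$. The function $N+p\cos\theta$ has an attracting zero $\theta_+\in(\pi/2,\pi)$, where $r=r_0$, and a repelling zero $-\theta_+$. Both initial angles are attracted by $\theta_+$. So after a bounded time $\dot J/J\ge c>0$, as long as $J\le J_0$ and $(I_1,I_2)$ stays near the slow orbit. On this time interval $\int_0^tJ\le CJ(t)$, and therefore
\[
|(I_1,I_2)(t)-\mathcal I(T_m+\eps t)|\le CJ(t),\qquad|\theta-\theta_+|\le C(e^{-ct}+\eps+J(t)).
\]
These bounds keep the solution near the slow orbit. Integrating the equation for $\log J$ gives
\[
\eps\log J(t)=-\Lambda+\int_{T_m}^{T_m+\eps t}(r_0-2\nu)\,dT+O(\eps).
\]
Hence $J$ reaches $J_0$ at a time $t_0$ with $T_m+\eps t_0=T_1+O(\eps)$. By \eqref{eq:E} we have $E=O(\eps)$ up to this time.

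Shift $t_0$ to $0$ and let $\eps\to0$ along any sequence on which $\sfp$ converges. Every limit is a solution for $\eps=0$ with $E=0$ which leaves $\{J=0\}$ at $(X(\sfp),D^+)$. So it is the first orbit of Step~1, and the solution reaches $\Sigma$ transversally. This gives the first two components of $Z_j^+$ in \eqref{eq:lim}. The third follows from Duhamel's formula for \eqref{eq:E} and dominated convergence. Here $K_+=\frac12\int_{-\infty}^0e^{2\nu t}J\,dt$ along the limit orbit, with $t=0$ on $\Sigma$.

In backward time $\theta$ is attracted by $-\theta_+$ modulo $2\pi$, and $J$ grows at the rate $r_0+2\nu$. The same argument applies, with $K_-=\frac12\int_0^\infty e^{2\nu t}J\,dt$. Dominated convergence is justified since $J\le Ce^{-(2\nu+c)t}$. The initial value of $E$ contributes $O(e^{(2\nu T_m-\Lambda)/\eps})$, which is exponentially small. This proves \eqref{eq:lim}.

For $j=0$ the angle runs through the values $\pi$, $2\pi-\theta_+$, $\pi$, $\theta_+$, $\pi$. For $j=1$ it runs through $-\pi$, $-\theta_+$, $0$, $\theta_+$, $\pi$. This proves (i).

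\emph{Step 4: matching.} Write $\sfp_n=(x_n,D_n^-,D_n^+)$. By \eqref{eq:lim}, the equations in (ii) have the form
\begin{gather*}
J_+(X(\sfp_n),D_n^+)-J_-(x_{n+1},D^-_{n+1})=e_n^1,\qquad D_n^+-D_{n+1}^-=e_n^2,\\
K_+(\sfp_n)(3-D_n^+)+K_-(\sfp_{n+1})(3-D^-_{n+1})=e^3_n .
\end{gather*}
The $e_n^i$ are continuous functions of $\sfp$. They are uniformly as small as we wish if first $\eps$ and then $\eps_0$ is chosen small. Since $K_\pm>0$, the system is equivalent to
\[
x_n=\varphi^{-1}\bigl(J_-(x_{n+1},3)+\hat e^1_n\bigr),\qquad D_n^+=3+\hat e_n^2,\qquad D_{n+1}^-=3+\hat e_n^3,
\]
with continuous functions satisfying $|\hat e_n^1|\le Cl'$ and $|\hat e^2_n|,|\hat e_n^3|\le l'$. We add the equation $D_0^-=3$. By \eqref{eq:hyp}, the map $\varphi^{-1}\circ J_-(\cdot,3)$ is a contraction near its fixed point $x_*$. As $l'\ll l$, the right-hand sides define a continuous self-map of the compact convex set $\cQ^{\N_0}$. The Schauder--Tychonoff theorem gives a fixed point.
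\end{proof}

\section{Chaos at the onset of instability}\label{sec:chaos}

From now on the objects of Proposition~\ref{prop:ode} are fixed.

\begin{prop}[Criterion for chaos]\label{prop:red}
There is an absolute constant $\eps_1>0$ with the following property. Assume (O1), (O2), and that for some $\fg_0>0$
\[
|\fg(e)/\fg_0-i|\le\eps_1\qquad\text{for all }e .
\]
Then the conclusion of Theorem~\ref{thm:main}(c) holds.
\end{prop}

\begin{proof}
The depth $H$ is now fixed, and constants may depend on it. We call the set $\{|k-k_c|\le r_*\}\cup\{|k+k_c|\le r_*\}$ the \emph{band}, where $r_*<|k_c|/4$ is small and fixed. For $R$ slightly above $R_c$ put $q^2=\Re\lambda(k_c,R)$. Then $q^2\asymp R-R_c$. By (O2),
\begin{align*}
\Re\lambda(k_c+x,R)&=q^2-\mathsf Q_1(x)+O(|x|^3+q^2|x|),\\
\Im\lambda(k_c+x,R)&=\text{(affine in $x$)}+\mathsf Q_2(x)+O(|x|^3+q^2|x|^2).
\end{align*}
In suitable linear coordinates, $\mathsf Q_1=x_1^2+x_2^2$ and $\mathsf Q_2=\omega_1x_1^2+\omega_2x_2^2$ with $\omega_1\ne\omega_2$.

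\emph{Step 1: the lattice.} Consider parallelograms with vertices $x^{1,2}=x^0\pm x'$ and $x^{3,4}=x^0\pm x''$. The map
\[
(x^0,x',x'')\mapsto\bigl(1-\mathsf Q_1(x^1),\dots,1-\mathsf Q_1(x^4),\ 2\mathsf Q_2(x'')-2\mathsf Q_2(x')\bigr)\in\R^5
\]
vanishes at $x^0=0$, $x'=(1,1)/\sqrt2$, $x''=(1,-1)/\sqrt2$. It is a submersion there. Indeed, $x^0$ and the lengths of $x',x''$ control the first four entries, and a rotation of $x'$ changes only the last one. So for small $\chi>0$ it takes the value $\chi\cdot(\eps/2,\eps,-\nu,-\nu,-1)$ at a nearby parallelogram.

Let $\Gamma_0$ be the lattice generated by $x^3-x^1$ and $x^4-x^1$. The set $x^1+\Gamma_0$ contains the four vertices, and $\mathsf Q_1\ge4$ at all its other points. Choose a point of $q\Gamma_0$ within $O(q)$ of $k_c+qx^1$, and move it to $k_c+qx^1$ by a linear map $1+O(q)$. Then move the two generators of the image lattice by $O(1/L)$ to points of $\Gamma_L$. We obtain a sublattice $\Gamma\subset\Gamma_L$ which contains points
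\[
k_n=k_c+q\bigl(x^n+O(q+(Lq^2)^{-1})\bigr),\qquad k_1+k_2=k_3+k_4 .
\]
Put $\rho^2=\chi q^2$ and $\lambda_n=\lambda(k_n,R)$. For fixed $\chi$, the numbers $\lambda_n/\rho^2$ satisfy \eqref{eq:param} up to an error which tends to zero with $q+(Lq^2)^{-1}$. All points of $\Gamma$ in the band other than $\pm k_n$ have $\Re\lambda\le-q^2$. We restrict \eqref{eq:y} to the invariant subspace of real fields with Fourier support in $\Gamma$.

\emph{Step 2: uniform estimates.} We use the norms
\[
|y|_0=\sum_{k\in\Gamma}\|y_k\|_2,\qquad|y|_1=\sum_{k\in\Gamma}\bigl(\|y_k'\|_2+(1+|k|)\|y_k\|_2\bigr).
\]
Since $\|y_k\|_\infty\le C\|y_k'\|_2$ and $\|w(y_k)\|_\infty\le C|k|\|y_k\|_2$, we have
\[
|B(y,\hat y)|_0\le C|y|_1|\hat y|_1 .
\]
Let $\Pi$ project onto the critical eigenfunction $\zeta_k$ for $k$ in the band, and let it vanish on all other modes. Then
\begin{equation}\label{eq:sg}
|e^{tA}(1-\Pi)y|_1\le Ct^{-1/2}e^{-ct}|y|_0,
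\end{equation}
uniformly in $\Gamma$ and in $R$ near $R_c$. Indeed, for large $\kappa$ the operator $A_k$ is the sum of the self-adjoint operator $\mathbb P(\partial_z^2-\kappa^2)$ and an operator of norm $O(\kappa)$. For bounded $\kappa$, in the frame attached to $k$, it is a fixed sectorial operator plus a bounded one. The latter depends continuously on $R$ and on $(\kappa,\vartheta)$ in a compact set, including $\kappa=0$. So \eqref{eq:sg} follows from (O1), the stability of $A_{0,e}$ and compactness. In particular, \eqref{eq:y} is a semilinear parabolic equation, locally well-posed in the norm $|\cdot|_1$.

\emph{Step 3: the amplitude equations.} For $\sA=(\sA_1,\dots,\sA_4)$ let $y_\sA=\sum_n\sA_n\zeta_{k_n}e^{ik_n\cdot x}+\text{c.c.}$ Let $Y(\sA)$ be the real field, quadratic in $\sA$ and $\bar\sA$, which solves
\[
AY-\mathrm DY(\sA)[(\lambda_n\sA_n)_n]=B(y_\sA,y_\sA).
\]
The coefficients of $\sA_j\sA_l$ and $\sA_j\bar\sA_l$ in $Y$ are
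\[
-(\lambda_j+\lambda_l-A_{k_j+k_l})^{-1}B(\zeta_{k_j},\zeta_{k_l}),\qquad-(\lambda_j+\bar\lambda_l-A_{k_j-k_l})^{-1}\tilde B(\zeta_{k_j},\bar\zeta_{k_l}).
\]
Their wave vectors lie outside the band, so they are uniformly bounded. As $q\to0$ they approach the profiles $y_{(2)}$ and $y_{(0)}$ of Section~\ref{sec:landau}. We decompose
\[
y=y_\sA+Y(\sA)+y_c+y_s,
\]
where $y_c$ consists of the remaining critical modes and $\Pi y_s=0$. Then
\begin{equation}\label{eq:ys}
\partial_ty_s=Ay_s-(1-\Pi)\bigl(B(y,y)-B(y_\sA,y_\sA)\bigr)-\mathrm DY(\sA)[(\dot\sA_n-\lambda_n\sA_n)_n].
\end{equation}

Suppose that $y_c=y_s=0$ initially and that $|\sA|\le C\rho$ on a time interval. We allow $\sA$ to jump at finitely many times, with $y_c$ and $y_s$ kept continuous. We claim that, for small $\chi$ and $\rho$,
\begin{equation}\label{eq:boot}
|y_c|_1\le C\chi\rho,\qquad|y_s|_1\le C(\chi+\rho)\rho^2
\end{equation}
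on that interval, with a constant independent of its length.

Assume the weaker bounds $|y_c|_1\le\rho$ and $|y_s|_1\le\rho^2$. A product of two modes in the band lies outside the band, so $|\Pi B(y,y)|_0\le C\rho^3$. The modes of $y_c$ are damped at a rate of at least $q^2$. Hence $|y_c|_1\le C\rho^3/q^2=C\chi\rho$. The forcing in \eqref{eq:ys} is then $O(\chi\rho^2+\rho^3)$, and \eqref{eq:sg} gives the bound on $y_s$. A continuity argument proves \eqref{eq:boot}.

Between the jumps we conclude that
\[
\dot\sA_n=\lambda_n\sA_n+\sum_{k_j+k_l-k_m=k_n}\fg_{jlm}\sA_j\sA_l\bar\sA_m+O\bigl((\chi+\rho)\rho^3\bigr).
\]
The cubic terms come from $-\Pi\tilde B(y_\sA,Y(\sA))$. Thus $\fg_{jlm}-\fg(e)\to0$ as $q\to0$, where $e$ is the direction of $k_j-k_m$, and $e=0$ if $j=m$. The only relations $k_j+k_l-k_m=k_n$ are the trivial ones and those of the parallelogram.

We measure $\sA$ in units of $\rho\,\fg_0^{-1/2}$ and time in units of $\rho^{-2}$. The system becomes a perturbation of \eqref{eq:quartet}. The imaginary parts of the $\lambda_n$ enter the equations for $Z$ and $I_3-I_4$ only through the combination in \eqref{eq:param}. Hence \eqref{eq:I34} and \eqref{eq:Z} hold up to small errors, as long as $Z$ stays in a compact neighbourhood of the orbits of Proposition~\ref{prop:ode}(i). Here we use that \eqref{eq:I34} keeps $I_3-I_4$ of the size of these errors if it vanishes initially. The errors are below any prescribed absolute constant if we choose first $\eps_1$, then $\chi$, and then $q+(Lq^2)^{-1}$ small. The last condition is the hypothesis on $R$ and $L$ in Theorem~\ref{thm:main}(c).

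\emph{Step 4: prescribing the bursts.} Fix $(j_n)\in\{0,1\}^{\N_0}$ and $\sfp\in\cQ^{\N_0}$. A state $y$ is described by $Z$ and by the remaining variables
\[
I_3-I_4,\quad\arg\sA_1,\quad\arg\sA_2,\quad\arg\sA_3,\quad y_c,\quad y_s .
\]
Start with $Z=Z^-_{j_0}(\sfp_0)$ and all remaining variables equal to zero, and solve \eqref{eq:y} until $Z$ returns to $\Sigma$. At that moment reset $Z$ to $Z^-_{j_1}(\sfp_1)$, keep the remaining variables, and continue in the same way.

The orbits of Proposition~\ref{prop:ode}(i) have uniformly bounded duration and transversal ends. By Step~3 and Gronwall's inequality, the $n$-th piece follows the corresponding orbit closely and lasts at most a fixed rescaled time $T_*$. It ends at a point $Z^+_{j_n}(\sfp_n)+e_n(\sfp)$ with $|e_n|\le\eps_0$. By transversality and well-posedness, $e_n$ is a continuous function of $\sfp_0,\dots,\sfp_n$.

Proposition~\ref{prop:ode}(ii) now provides a sequence $\sfp$ for which all jumps vanish. We have thus found a global solution of \eqref{eq:y} with $|y|_1\le C\rho$, along which $\theta$ increases by $2\pi j_n$ between the $n$-th and the next crossing of $\Sigma$.

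\emph{Step 5: entropy.} Along these solutions $B(y,y)$ is bounded in $\rL^2(\Omega)$, and their initial data are bounded in $D(A)$. They are therefore strong solutions, and by analytic smoothing the union of their orbits is relatively compact in $\rH^1(\Omega)$. Its closure $\mathcal K_0$ is compact and forward invariant, and it satisfies the asserted $\rL^\infty$ bound. The function $Z$ is uniformly continuous on $\mathcal K_0$.

Suppose that the $Z$-components of two of our solutions stay within a small fixed distance up to the rescaled time $(n+1)T_*$. By Proposition~\ref{prop:ode}(i) they cross $\Sigma$ at nearly the same times, and the lifts of their angles $\theta$ stay close. So their first $n$ symbols agree. Hence $\mathcal K_0$ contains $2^n$ orbits which are pairwise separated in $\rH^1$, by a distance independent of $n$, within the time $(n+1)T_*\rho^{-2}$. This gives
\[
h_{\rm top}(\mathcal K_0)\ge\frac{\rho^2\log2}{T_*}\ge c\,(R-R_c).
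\]
The intersection of the forward images of $\mathcal K_0$ is invariant and has the same entropy. We obtain $\mathcal K$ by adding $\vE$ to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
By Propositions~\ref{prop:onset} and \ref{prop:landau}, the hypotheses of Proposition~\ref{prop:red} hold for large $H$, with $\fg_0=3|k_c|/(16H)$ and even with $\eps_1/2$ in place of $\eps_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ns}]
Let $\mathsf m=\nu_z/\nu_{\rH}$. In the units of Section~\ref{sec:main}, the only change is that the hydrostatic balance for the perturbation pressure $\pi'$ becomes
\[
\mathsf m(\partial_tw-\Delta w+u\cdot\nabla w)+\partial_z\pi'=0 .
\]
On the mode $k$ we still have $w=W_ky:=i\kappa\int_z^0y_1$. Testing with divergence-free fields shows that the linearized equation is
\[
(1+\mathsf mW_k^*W_k)\,\partial_ty=(A_k+\mathsf mT_k)y,
\]
where
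\[
T_k=-W_k^*(\kappa^2+ik\cdot\vE)W_k-(\partial_zW_k)^*(\partial_zW_k).
\]
The operators $W_k$ and $T_k$ are bounded, depend smoothly on $(\kappa,\vartheta,R)$, and vanish at $\kappa=0$. In the energy identity the production $\cP$ is unchanged and the dissipation is larger. So for bounded $R$, \eqref{eq:P1} excludes unstable modes with large $\kappa$, uniformly in $\mathsf m$.

For bounded $\kappa$, the generator is a perturbation of $A_k$ with relative bound $O(\mathsf m)$. By the energy identity its eigenvalues with $\Re\lambda\ge-1$ stay in a fixed bounded set. Hence the critical eigenvalue and eigenfunctions converge as $\mathsf m\to0$, together with their derivatives in $(k,R)$. For $R$ up to slightly above $R_c$, the rest of the spectrum stays in the open left half-plane.

By (O2) and the implicit function theorem there are $R_c^{\rm NS}\to R_c$ and $k_c^{\rm NS}\to k_c$ at which (O1) and (O2) hold, and all modes are damped for $R<R_c^{\rm NS}$. On bounded sets of wave vectors the quadratic term changes by $O(\mathsf m)$. So $\fg(e)$ converges as well, uniformly in $e$.

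Finally, the proof of Proposition~\ref{prop:red} applies to \eqref{eq:ns} with fixed $\mathsf m>0$, if $|\cdot|_0$ and $|\cdot|_1$ are taken for the full velocity $(y,w)$. The bilinear estimate is unchanged. The bound \eqref{eq:sg} follows as before, with the Stokes operator as the self-adjoint part.
\end{proof}

\appendix
\section{Explicit integrals}

\subsection*{The traces in Lemma~\ref{lem:energy}}
We use the depths $x=-z$ and $x'=-z'$. For $x<x'$ put
\[
\mathsf C=e^{-\kappa x'}\cosh\kappa x,\qquad \mathsf S=e^{-\kappa x'}\sinh\kappa x .
\]
The reproducing kernel of $\rH^1(-\infty,0)$ is $\mathsf C/\kappa$. Its primitives from the surface in $x$, in $x'$, and in both variables are $\mathsf S/\kappa^2$, $(1-\mathsf C)/\kappa^2$ and $(\kappa x-\mathsf S)/\kappa^3$. Expanding in a real orthonormal basis, we get
\begin{align*}
\|T\|_{\rm HS}^2&=\frac2{\kappa^2}\iint_{0<x<x'}e^{-x-x'}\cos(x'-x)\,\mathsf C\,(\kappa x-\mathsf S),\\
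\tr(T\bar T)&=\frac2{\kappa^2}\iint_{0<x<x'}e^{-x-x'}\cos(x'-x)\,\mathsf S\,(1-\mathsf C),\\
\tr T^2&=\frac2{\kappa^2}\iint_{0<x<x'}e^{-\gamma(x+x')}\,\mathsf S\,(1-\mathsf C).
\end{align*}
In the variables $x$ and $x'-x$ every term is a product of elementary integrals. The first two give
\begin{equation}\label{eq:tr1}
\begin{aligned}
4\|T\|^2_{\rm HS}-2\tr(T\bar T)&=\frac1\kappa\Bigl(\frac{1+\kappa+\kappa^2}{(1+\kappa)(2+2\kappa+\kappa^2)}-\frac1{2+4\kappa+4\kappa^2}\Bigr)\\
&=\frac12\cdot\frac{2+7\kappa+7\kappa^2+4\kappa^3}{2+8\kappa+15\kappa^2+15\kappa^3+8\kappa^4+2\kappa^5}\le\frac1{2+\kappa},
\end{aligned}
\end{equation}
where the inequality follows by comparing coefficients. The third gives
\begin{equation}\label{eq:tr2}
2|\tr T^2|=\Bigl|\frac{2\gamma+3\kappa}{\gamma(\gamma+\kappa)^2(\gamma+2\kappa)^2}\Bigr|\le\frac1{|\gamma+\kappa|^2}\le\frac1{2+\kappa}.
\end{equation}

\subsection*{The coefficient $c(0)$ in Lemma~\ref{lem:disp}}
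For $\vartheta=0$ the half-space spiral is $V=-2\bar\gamma e^{\gamma z}$. Hence
\[
M_\infty\mathbf 1=\bigl(\gamma e^{\gamma z}-\bar\gamma e^{\bar\gamma z}-2ize^{\gamma z},\ -2ize^{\bar\gamma z}\bigr),
\]
and $\cR_0M_\infty\mathbf 1=(a_1,b_1)$ with
\[
a_1=z+\Bigl(z-\frac3\gamma\Bigr)e^{\gamma z}+\frac{e^{\bar\gamma z}}{\bar\gamma},\qquad b_1=(z+\gamma)e^{\bar\gamma z}-\frac{3\,e^{\sqrt2\bar\gamma z}}{\sqrt2\,\bar\gamma}.
\]
An integration by parts gives $\ell M_\infty(a,b)=-i\int\bigl(Ua+\frac12V(a+b)\bigr)$. Therefore
\begin{equation}\label{eq:c0}
c(0)=\int_{-\infty}^0\bigl(2\gamma e^{\gamma z}-\bar\gamma e^{\bar\gamma z}\bigr)a_1+\int_{-\infty}^0\gamma e^{\gamma z}b_1=-\frac94\bar\gamma+\frac{1-\sqrt2}4\gamma ,
\end{equation}
and $\Re c(0)=-2-\sqrt2/4$.

\begin{thebibliography}{99}
\bibitem{Bin} T. Binz, The Ekman spiral in primitive equations with wind-driven boundary conditions and Coriolis force, arXiv:2507.20031.
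\bibitem{Cad} M. Cadiot, The Navier--Stokes equations are chaotic, arXiv:2612.09214.
\bibitem{CT} C. Cao, E. S. Titi, Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics, Ann. of Math. 166 (2007).
\bibitem{DG} B. Desjardins, E. Grenier, Linear instability implies nonlinear instability for various types of viscous boundary layers, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003).
\bibitem{Ekm} V. W. Ekman, On the influence of the earth's rotation on ocean currents, Ark. Mat. Astron. Fys. 2 (1905).
\bibitem{FK} A. J. Faller, R. E. Kaylor, A numerical study of the instability of the laminar Ekman boundary layer, J. Atmos. Sci. 23 (1966).
\bibitem{FS} A. Fischer, J. Saal, On instability of the Ekman spiral, Discrete Contin. Dyn. Syst. Ser. S 6 (2013).
\bibitem{GS} Y. Giga, J. Saal, Uniform exponential stability of the Ekman spiral, Ark. Mat. 53 (2015).
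\bibitem{GGMP} F. Giuliani, M. Guardia, P. Martin, S. Pasquali, Chaotic-like transfers of energy in Hamiltonian PDEs, arXiv:2006.09309.
\bibitem{GM} E. Grenier, N. Masmoudi, Ekman layers of rotating fluids, the case of well prepared initial data, Comm. Partial Differential Equations 22 (1997).
\bibitem{HHMS} M. Hess, M. Hieber, A. Mahalov, J. Saal, Nonlinear stability of Ekman boundary layers, Bull. Lond. Math. Soc. 42 (2010).
\bibitem{HK} M. Hieber, T. Kashiwabara, Global strong well-posedness of the three dimensional primitive equations in $L^p$-spaces, Arch. Ration. Mech. Anal. 221 (2016).
\bibitem{HP} D. W. Hughes, M. R. E. Proctor, Chaos and the effect of noise in a model of three-wave mode coupling, Physica D 46 (1990).
\bibitem{INT} G. Iooss, H. B. Nielsen, H. True, Bifurcation of the stationary Ekman flow into a stable periodic flow, Arch. Ration. Mech. Anal. 68 (1978).
\bibitem{Lil} D. K. Lilly, On the instability of Ekman boundary flow, J. Atmos. Sci. 23 (1966).
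\bibitem{Lin} X.-B. Lin, Using Melnikov's method to solve Silnikov's problems, Proc. Roy. Soc. Edinburgh Sect. A 116 (1990).
\bibitem{OTZ} I. I. Ovsyannikov, D. Turaev, S. Zelik, Bifurcation to chaos in the complex Ginzburg--Landau equation with large third-order dispersion, arXiv:1410.0825.
\bibitem{Pre} S. Preethi, A. Kamboj, R. Patne, P. A. L. Narayana, K. C. Sahu, A new instability driven by the combined effect of wind stress and rotation in a sheared liquid layer, arXiv:2511.15749.
\bibitem{RT} D. Ruelle, F. Takens, On the nature of turbulence, Comm. Math. Phys. 20 (1971).
\bibitem{RO} D. A. Russell, E. Ott, Chaotic (strange) and periodic behavior in instability saturation by the oscillating two-stream instability, Phys. Fluids 24 (1981).
\bibitem{Sch} G. Schneider, Error estimates for the Ginzburg--Landau approximation, Z. Angew. Math. Phys. 45 (1994).
\bibitem{SG} K. Seshasayanan, B. Gallet, Surface gravity waves propagating in a rotating frame: the Ekman--Stokes instability, arXiv:1910.11020.
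\bibitem{Spo} G. F. Spooner, Stability of free-surface Ekman layers, J. Phys. Oceanogr. 13 (1983).
\bibitem{TZ} D. Turaev, S. Zelik, Analytical proof of space-time chaos in Ginzburg--Landau equations, arXiv:1002.3406.
\end{thebibliography}

\end{document}
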